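\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\def\eps{\varepsilon}
\def\le{\leqslant}\def\ge{\geqslant}
\def\d{\,\mathrm d}

\begin{document}
\title[Sums of powers of primes]{Sums of powers of primes:\\ lowering Hua's constant}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{11P32, 11P05, 11P55}
\keywords{Waring--Goldbach problem, diminishing ranges, large values.}

\begin{abstract}
Let $H(k)$ be the least $s$ such that every large integer satisfying the natural congruence condition is a sum of $s$ $k$-th powers of primes. We prove that
\[
H(k)\le \tfrac{19}{5}k\log k+\tfrac15k\log\log k+6k
\]
for all large $k$. The leading coefficient had stood at $4$ since the work of Hua in the 1940s.
\end{abstract}
\maketitle

\section{Introduction}
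Vinogradov's three primes theorem brought the equation
\begin{equation}\label{1.1}
n=p_1^k+\dots+p_s^k,
\end{equation}
to be solved in primes $p_j$, within reach of the circle method. Its study is known as the Waring--Goldbach problem. When $p^\tau$ is the exact power of $p$ dividing $k$, put $\gamma=\tau+2$ if $p=2$ and $\tau>0$, and $\gamma=\tau+1$ otherwise. Let $K(k)$ be the product of the numbers $p^\gamma$ over the primes with $(p-1)\mid k$. Every prime $p>k+1$ satisfies $p^k\equiv1\pmod{K(k)}$. Accordingly, $H(k)$ is defined as the least $s$ for which \eqref{1.1} is soluble for all large $n\equiv s\pmod{K(k)}$. One expects $H(k)$ to grow linearly with $k$.

Hua \cite{Hua38} proved in 1938 that $H(k)\le2^k+1$. In the following decade he combined diminishing ranges with Vinogradov's mean value theorem to obtain
\begin{equation}\label{1.2}
H(k)\le k(4\log k+2\log\log k+O(1))
\end{equation}
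(see \cite{Hua65}). This was first improved by Kumchev and Wooley \cite{KW1} in 2016. Once the main conjecture in Vinogradov's mean value theorem had been proved \cite{BDG}, the same authors \cite{KW2} showed that for large $k$ one has
\begin{equation}\label{1.3}
H(k)\le(4k-2)\log k-(2\log2-1)k-3 .
\end{equation}
This is the strongest bound hitherto, and its leading term is still that of Hua.\footnote{A smaller leading coefficient is mentioned in passing, without proof, in the preprint \cite[\S1.3]{KT}. We know of no proof, and the later papers \cite{KW1,KW2} take \eqref{1.2} as the previous record.}

The situation for the corresponding number $G(k)$ in Waring's problem is quite different. Wooley \cite{Woo} brought the coefficient of $k\log k$ down to $1$, Br\"udern and Wooley \cite{BW1} sharpened the secondary term, and Chow and Dietmann \cite{CD} have now shown that $G(k)\ll k$. All of these results depend on variables that factorise, and so they do not apply to primes. We show that Hua's coefficient can nonetheless be lowered.

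\begin{theorem}\label{thm1.1}
Let $k$ be sufficiently large, and suppose that
\[
s\ge\tfrac{19}{5}k\log k+\tfrac15k\log\log k+6k-1 .
\]
Then \eqref{1.1} has a solution in primes for all large $n\equiv s\pmod{K(k)}$. In particular,
\[
H(k)\le\tfrac{19}{5}k\log k+\tfrac15k\log\log k+6k .
\]
\end{theorem}

The order of magnitude remains $k\log k$, so the expected linear bound is still open. The point of the theorem is that it passes a barrier in the classical argument. In the method of diminishing ranges, a prime of size $X$ reduces the number still to be represented from about $X^k$ to about $X^{k-1}$. Call this one step. With Weyl exponents of order $k^{-2}$ one needs roughly $2k\log k$ steps, and a better constant in the Weyl exponent saves only $O(k)$ of them. Each step costs two primes, because the estimates are mean squares. This factor $2$ is an instance of the square root barrier. We shall see that during the first half of the descent, three primes suffice for almost $\frac53$ steps. The coefficient $2+2$ then becomes $\frac95+2$.

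There are two ingredients. First, we cut the unit circle into short cells and sort them by the size of the mean square of a Weyl sum. The heavy cells turn out to be very sparse. After restriction to them, one prime does the work of almost $\frac53$ steps in a mean square estimate. Dissections according to the size of a generating function are used by Br\"udern and Wooley \cite{BW2} under the name of pruning by size. Our bound for the heavy cells is a large values estimate in the tradition of Hal\'asz and Montgomery (see \cite{Mon}). An estimate of that type, for pointwise values on the fibres of the map $\alpha\mapsto m^k\alpha$, is also central to \cite{CD}.

Second, we estimate the contribution of the light cells without taking absolute values on the circle. For a given $n$, the equation \eqref{1.1} confines the next two larger primes to short intervals. The little freedom that these two variables retain makes up for the missing primes, as we show by counting lattice points near curves.

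Section 2 collects simple facts about mean squares, and Section 3 uses the circle method to reduce the theorem to a property of diminishing ranges. In Section 4 we recover Hua's coefficient, introduce our ranges and state the key lemma. The dissection by size is carried out in Section 5 and the lattice points are counted in Section 6. The key lemma is proved in Section 7, and the theorem in Section 8.

\section{Local mean squares}
Throughout, $k$ is a fixed integer exceeding a suitable absolute constant, $P$ is a large real number, and $L=\log P$. Every parameter that serves as the size of a prime has the order of magnitude $P^\lambda$ for some fixed $\lambda\in(0,1]$. Statements involving $\eps$ are asserted for all $\eps>0$. Implicit constants may depend on $k$, $s$, $\eps$ and the exponents $\lambda$. We write $e(z)=\mathrm e^{2\pi iz}$, and $\|\alpha\|$ is the distance from $\alpha$ to the nearest integer.

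For $g:\mathbb Z\to\mathbb C$ put $\widehat g(\alpha)=\sum_m g(m)e(\alpha m)$. We write $\|g\|_r$ for the $\ell^r$-norm and $g*h$ for convolution. We say that $g$ \emph{lives at scale} $M$ if it is supported in $[0,CM]$ for some $C\ll1$. Let $\mu_X$ be the uniform probability measure on the set $\{p^k:X<p\le2X\}$, and put $f_X=\widehat\mu_X$. By Chebyshev's estimates,
\begin{equation}\label{2.1}
\|\mu_X\|_\infty\ll L/X .
\end{equation}

We use the large sieve \cite{Mon} in the following form. Let $M\ge1$, and suppose that no arc of length $1/M$ in $\mathbb R/\mathbb Z$ contains more than $m$ of the points $\phi_r$. If $x$ runs over the integers in an interval of length $O(M)$, then
\begin{equation}\label{2.2}
\sum_r\Big|\sum_xc_xe(x\phi_r)\Big|^2\ll mM\sum_x|c_x|^2 .
\end{equation}

For $g\in\ell^2(\mathbb Z)$ and $M\ge1$, define the local mean square
\[
E(g,M)=\sup_{\beta\in\mathbb R}\int_{-1/M}^{1/M}|\widehat g(\beta+\gamma)|^2\d\gamma .
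\]
When $g$ has finite support, Gallagher's lemma \cite[Lemma 1]{Gal} gives
\begin{equation}\label{2.3}
\int_{-1/M}^{1/M}|\widehat g(\beta+\gamma)|^2\d\gamma\ll M^{-2}\int_{\mathbb R}\Big|\sum_{x<m\le x+M/2}g(m)e(\beta m)\Big|^2\d x .
\end{equation}
On opening the square, we infer that
\begin{equation}\label{2.4}
E(g,M)\ll M^{-1}\sum_{|m-m'|\le M}|g(m)g(m')| .
\end{equation}
An interval of length $M\ge X^{k-1}$ has $\mu_X$-measure $O(LMX^{-k})$, by \eqref{2.1}. Hence
\begin{equation}\label{2.5}
E(\mu_X,M)\ll LX^{-k}\qquad(M\ge X^{k-1}).
\end{equation}

\begin{lemma}\label{lem2.1}
Suppose that $g$ lives at scale $M\ge1$ and that $h$ has finite support. Then
\[
\|g*h\|_2^2\ll M\|g\|_2^2\,E(h,M).
\]
\end{lemma}

\begin{proof}
Divide $[0,1]$ into $\lceil M\rceil$ closed intervals of equal length, and let $\alpha_r$ be a point at which $|\widehat g|$ is maximal on the $r$-th interval. By Parseval's identity,
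\[
\|g*h\|_2^2=\int_0^1|\widehat g(\alpha)\widehat h(\alpha)|^2\d\alpha\le E(h,M)\sum_r|\widehat g(\alpha_r)|^2 .
\]
Now apply \eqref{2.2}.
\end{proof}

We call a sequence $X_1\ge X_2\ge\dots\ge X_r$ a \emph{chain} if $X_j^k/X_{j+1}^k\le X_j$ for $1\le j<r$. Here $r$ is bounded in terms of $k$. The next lemma is the classical principle of diminishing ranges.

\begin{lemma}\label{lem2.2}
Let $X_1,\dots,X_r$ be a chain, and put $g=\mu_{X_1}*\dots*\mu_{X_r}$. Then every interval of length $M\ge X_r^{k-1}$ has $g$-measure $O(L^rMX_1^{-k})$. Moreover,
\[
X_1^k\|g\|_2^2\ll L^rX_r^{k-1}.
\]
\end{lemma}

\begin{proof}
By subdivision we may suppose that $M=X_r^{k-1}$. Put $M_j=X_{j+1}^k$ for $j<r$, and $M_r=M$, so that $M_j\ge X_j^{k-1}$ for all $j$. Suppose that $p_1^k+\dots+p_r^k$ is to lie in the given interval and that $p_1,\dots,p_{j-1}$ have been chosen. Then $p_j^k$ is confined to an interval of length $O(M_j)$, which has $\mu_{X_j}$-measure $O(LM_jX_j^{-k})$. The product of these bounds gives the first claim. The second follows because $\|g\|_2^2\le\|g\|_\infty$.
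\end{proof}

\section{The circle method}
Consider a list of sizes $X_j=P^{\lambda_j}$ $(1\le j\le t)$, with fixed exponents $\lambda_j\in(0,1]$, and put $\nu=\mu_{X_1}*\dots*\mu_{X_t}$. We call the list \emph{regular} if, for all large $P$, there is a decomposition $\nu=\nu_1+\nu_2$ into functions that live at scale $P^k$ and satisfy
\begin{equation}\label{3.1}
\int_0^1|\widehat\nu_1(\alpha)|\d\alpha\ll P^{-k+1/k+\eps},\qquad \|\nu_2\|_\infty\ll P^{-k-1/k+\eps}.
\end{equation}
In this section we show that a regular list of length $t$ yields $H(k)\le t+4k$. Only standard tools are needed.

Let $X\asymp P$. Write $\mathfrak M(Q)$ for the union of the sets $\{\alpha\in[0,1]:|q\alpha-a|\le QX^{-k}\}$ with $0\le a\le q\le Q$ and $(a,q)=1$. Put $\mathfrak M=\mathfrak M(X^{1/k^2})$ and $\mathfrak m=[0,1]\setminus\mathfrak M$. We quote two estimates for the sum
\[
G(\alpha)=\sum_{X<p\le2X}e(\alpha p^k).
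\]

Let $\sigma=1/(k(k-1))$ and $X^{2\sigma/3}\le Q\le X^{9/20}$. By \cite[Lemma 2.2]{KW2}, one has $G(\alpha)\ll X^{1-\sigma/3+\eps}$ for $\alpha\in[0,1]\setminus\mathfrak M(Q)$. Consequently,
\begin{equation}\label{3.2}
\sup_{\alpha\in\mathfrak m}|f_X(\alpha)|\ll X^{-1/(3k^2)}.
\end{equation}
Next, suppose that $1\le q\le Q\le X$, $(a,q)=1$ and $|q\alpha-a|<QX^{-k}$, and write $\Upsilon=(q+X^k|q\alpha-a|)^{-1}$. Then \cite[Theorem 2]{Kum} asserts that
\begin{equation}\label{3.3}
G(\alpha)\ll q^\eps XL^c\,\Upsilon^{1/2}+Q^{1/2}X^{11/20+\eps},
\end{equation}
where $c$ is an absolute constant.

\begin{lemma}\label{lem3.1}
Let $u\ge4k$ be fixed. Suppose that $N$ is an integer with $2uX^k\le N\le3uX^k$ and $N\equiv u\pmod{K(k)}$. Then
\[
\int_{\mathfrak M}f_X(\alpha)^ue(-\alpha N)\d\alpha\gg X^{-k}.
\]
\end{lemma}

\begin{proof}
The integral is real, by symmetry. By \eqref{3.3} we have $f_X(\alpha)\ll L^{c+1}\Upsilon^{1/3}$ on $\mathfrak M$. The integral of $\Upsilon^3$ over $\mathfrak M$ is $O(X^{-k})$, and $\Upsilon\le L^{-B}$ on $\mathfrak M\setminus\mathfrak M(L^B)$. The latter set therefore contributes $o(X^{-k})$ when $B$ is a sufficiently large constant.

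Let $w$ be the probability density on $(X^k,(2X)^k]$ that is proportional to $y^{1/k-1}/\log y$, and put
\[
v(\beta)=\int w(y)e(\beta y)\d y,\qquad S(q,a)=\sum_{\substack{x=1\\(x,q)=1}}^qe(ax^k/q).
\]
On $\mathfrak M(L^B)$, the Siegel--Walfisz theorem shows that for every fixed $A$,
\[
f_X(a/q+\beta)=\varphi(q)^{-1}S(q,a)v(\beta)+O(L^{-A}).
\]
The familiar bounds $S(q,a)\ll q^{1/2+\eps}$ and $v(\beta)\ll(1+X^k|\beta|)^{-1}$ allow us to complete the singular series and the singular integral. Thus the integral in the lemma equals $\mathfrak S(N)w^{*u}(N)+o(X^{-k})$, where $w^{*u}$ is the $u$-fold convolution of $w$ and
\[
\mathfrak S(N)=\sum_{q=1}^\infty\varphi(q)^{-u}\sum_{\substack{a=1\\(a,q)=1}}^qS(q,a)^ue(-aN/q).
\]
We have $w\asymp X^{-k}$ on its support and $N/u\in[2X^k,3X^k]$, whence $w^{*u}(N)\gg X^{-k}$. Finally, Hua \cite[Theorem 12]{Hua65} showed that $\mathfrak S(N)\gg1$ whenever $u\ge3k+1$ and $N\equiv u\pmod{K(k)}$.
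\end{proof}

\begin{lemma}\label{lem3.2}
Suppose that there is a regular list of length $t$, and let $s\ge t+4k$. Then \eqref{1.1} is soluble for all large $n\equiv s\pmod{K(k)}$.
\end{lemma}

\begin{proof}
Put $u=s-t$, $X=(n/(3u))^{1/k}$ and $P=X/(2t)$. For $\mathfrak B\subset[0,1]$, write
\[
\mathscr I(g,\mathfrak B)=\int_{\mathfrak B}\widehat g(\alpha)f_X(\alpha)^ue(-\alpha n)\d\alpha .
\]
By orthogonality, $\mathscr I(g,[0,1])=(g*\mu_X^{*u})(n)$. It is therefore enough to show that $\mathscr I(\nu,[0,1])>0$.

If $\nu(m)\ne0$, then $0\le m\le X^k$ and $m\equiv t\pmod{K(k)}$. Lemma \ref{lem3.1} applies with $N=n-m$. Averaging over $m$ with respect to $\nu$ gives $\mathscr I(\nu,\mathfrak M)\gg P^{-k}$. On the minor arcs, \eqref{3.1} and \eqref{3.2} yield
\[
\mathscr I(\nu_1,\mathfrak m)\ll P^{-4/(3k)}P^{-k+1/k+\eps}.
\]
The set $\mathfrak M$ has measure $O(P^{-k+2/k^2})$, and $\|\nu_2\|_1\ll P^k\|\nu_2\|_\infty$. Hence
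\[
|\mathscr I(\nu_2,\mathfrak m)|\le|\mathscr I(\nu_2,[0,1])|+|\mathscr I(\nu_2,\mathfrak M)|\ll P^{2/k^2}\|\nu_2\|_\infty .
\]
By \eqref{3.1}, it follows that $\mathscr I(\nu,\mathfrak m)=o(P^{-k})$, and the proof is complete.
\end{proof}

\section{Interlude}
Hua's coefficient now follows quickly. Take $r=\lceil2k\log k\rceil+1$ and consider the chain $X_j=P^{(1-1/k)^{j-1}}$ $(1\le j\le r)$, for which $X_r\le P^{1/k^2}$. List each member twice, so that $\nu=g*g$ with $g$ as in Lemma \ref{lem2.2}. Then
\[
\int_0^1|\widehat\nu(\alpha)|\d\alpha=\|g\|_2^2\ll P^{-k+1/k+\eps}.
\]
The list is regular with $\nu_2=0$, and Lemma \ref{lem3.2} gives $H(k)\le4k\log k+4k+4$.

Our list is thinner. From now on put
\[
\delta=\frac1{\log k},\qquad\theta=1-\frac{5/3-\delta}{k},
\]
and
\begin{equation}\label{4.1}
I=\Big\lfloor\frac{\log(k\delta/14)}{\log(1/\theta)}\Big\rfloor,\qquad J=\lceil k\log(14k/\delta)\rceil+1 .
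\end{equation}
For $i\ge0$ let $Y_i=P^{\theta^i}$, and define $U_i$ and $V_i$ so that
\begin{equation}\label{4.2}
U_i^k=Y_i^{k-1/3+\delta},\qquad V_i^k=Y_i^{k-1+\delta},\qquad Y_{i+1}^k=Y_i^{k-5/3+\delta}.
\end{equation}
For $1\le j\le J$, let $W_j=Y_{I+1}^{(1-1/k)^{j-1}}$. The choice \eqref{4.1} ensures that
\begin{equation}\label{4.3}
Y_I\ge P^{14/(k\delta)}>Y_{I+1}\qquad\text{and}\qquad W_J\le P^{1/k^2}.
\end{equation}

We shall use two chains. Note that $Y_i\ge U_i\ge V_i\ge Y_i^{1-1/k}$. It follows from \eqref{4.2} that
\begin{equation}\label{4.4}
Y_0,U_0,V_0,\ Y_1,U_1,V_1,\ \dots,\ Y_I,U_I,V_I,\ W_1,\dots,W_J
\end{equation}
is a chain. Moreover,
\[
V_i^k/U_{i+1}^k=Y_i^{2/3}Y_{i+1}^{1/3-\delta}\le Y_i^{1-\delta}\le V_i .
\]
We may therefore delete $Y_1,\dots,Y_I$, and the sequence
\begin{equation}\label{4.5}
Y_0,U_0,V_0,\ U_1,V_1,\ \dots,\ U_I,V_I,\ W_1,\dots,W_J
\end{equation}
is again a chain.

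\begin{lemma}\label{lem4.1}
Form a list by taking each of $Y_0,U_0,V_0,W_1,\dots,W_J$ twice, and each of $Y_i,U_i,V_i$ $(1\le i\le I)$ once. Then this list is regular.
\end{lemma}

The product of the sizes in this list is $P^{\kappa k}$, where $\kappa\to\frac95$ as $k\to\infty$. Even square root cancellation would thus leave $\widehat\nu$ with size about $P^{-9k/10}$, and so one cannot expect \eqref{3.1} to hold with $\nu_2=0$. The next three sections construct and estimate a suitable $\nu_2$.

\section{Dissection by size}
The two functions in the next lemma have different uses. For $\mu^\sharp$, the bound \eqref{2.5} persists on intervals that are longer by a factor of almost $Y^{2/3}$. For $\mu^\flat$, it is improved by a power of $Y$ on intervals that are slightly shorter.

\begin{lemma}\label{lem5.1}
There is a decomposition $\mu_Y=\mu^\sharp+\mu^\flat$ into functions supported in $[0,(2Y)^k]$ such that
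\[
E(\mu^\sharp,Y^{k-5/3+\delta})\ll Y^{-k+\eps}\qquad\text{and}\qquad E(\mu^\flat,Y^{k-1+\delta})\ll Y^{-k-\delta/3+\eps}.
\]
\end{lemma}

In this section we write
\[
Q=Y^\delta,\qquad M=\lceil Y^{k-1}Q\rceil,\qquad M_0=Y^{k-5/3}Q .
\]
The intervals $[r/M,(r+1)/M)$ with $r\in\mathbb Z$ are called \emph{cells}, and the \emph{mass} of the $r$-th cell is
\[
\mathfrak e(r)=Y^k\int_{r/M}^{(r+1)/M}|f_Y(\alpha)|^2\d\alpha .
\]
We deduce Lemma \ref{lem5.1} from a large values estimate for these masses.

\begin{lemma}\label{lem5.2}
Let $\beta\in\mathbb R$, and let $\mathscr R$ be a set of $R$ integers $r$ with $|r/M-\beta|\le2/M_0$. Then
\[
\sum_{r\in\mathscr R}\mathfrak e(r)\ll L^2\big(1+R^2Q^{-1}+RQ^2Y^{-2/3}\big).
\]
\end{lemma}

\begin{proof}
For $Y/2\le\xi\le2Y$, let $\mathscr P(\xi)$ be the set of primes $p\in(Y,2Y]$ with $\xi^k<p^k\le\xi^k+M/2$. These primes satisfy $0<p-\xi\ll Q$. Put
\[
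S_r(\xi)=Q^{-1}\sum_{p\in\mathscr P(\xi)}e(rp^k/M).
\]
We apply \eqref{2.3} at the point $r/M$ and substitute $x=\xi^k$. In view of \eqref{2.1}, this gives
\begin{equation}\label{5.1}
\mathfrak e(r)\ll L^2Y^{-1}\int_{Y/2}^{2Y}|S_r(\xi)|^2\d\xi .
\end{equation}

Write $\gamma_r=r/M-\beta$ and $\phi_r=k\xi^{k-1}\gamma_r$. For $p\in\mathscr P(\xi)$ one has
\[
p^k=(1-k)\xi^k+k\xi^{k-1}p+O(Y^{k-2}Q^2),
\]
and $\gamma_rY^{k-2}Q^2\ll QY^{-1/3}$ for $r\in\mathscr R$. Hence
\[
|S_r(\xi)|=Q^{-1}\Big|\sum_{p\in\mathscr P(\xi)}e(\beta p^k)e(p\phi_r)\Big|+O(QY^{-1/3}).
\]
Let $b(\xi)$ be the number of pairs $r,r'\in\mathscr R$ with $|r-r'|>2^k$ and $\|\phi_r-\phi_{r'}\|\le1/Q$. An arc of length $1/Q$ contains $O(1+b(\xi))$ of the points $\phi_r$. By \eqref{2.2}, therefore,
\begin{equation}\label{5.2}
\sum_{r\in\mathscr R}|S_r(\xi)|^2\ll1+b(\xi)+RQ^2Y^{-2/3}.
\end{equation}

Fix a pair with $j=|r-r'|>2^k$, and consider the function
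\[
\psi(\xi)=|\phi_r-\phi_{r'}|=kj\xi^{k-1}/M
\]
on $[Y/2,2Y]$. It satisfies $1/Q<\psi(\xi)\ll j/Q$ and $\psi'(\xi)\gg j/(QY)$. Any integer within $1/Q$ of a value of $\psi$ is thus positive and $O(j/Q)$, so there are $O(j/Q)$ such integers. For each of them, the corresponding $\xi$ form a set of measure $O(Y/j)$. Hence the pair is counted by $b(\xi)$ only on a set of measure $O(Y/Q)$, and
\[
\int_{Y/2}^{2Y}b(\xi)\d\xi\ll R^2Y/Q .
\]
The lemma follows from \eqref{5.1} and \eqref{5.2}.
\end{proof}

\begin{proof}[The proof of Lemma \ref{lem5.1}]
Call the $r$-th cell \emph{heavy} if $\mathfrak e(r)\ge Q^{-1/3}$, and \emph{light} otherwise. This depends only on $r$ modulo $M$.

Consider the heavy cells that meet an interval $[\beta-1/M_0,\beta+1/M_0]$. Since $Q^{5/2}\le Y^{2/3}$, Lemma \ref{lem5.2} shows that any collection of at most $Q^{1/2}$ of them has total mass $O(L^2)$. A collection of $\lfloor Q^{1/2}\rfloor$ heavy cells would have total mass $\gg Q^{1/6}$, which is impossible when $P$ is large. So there are fewer than $Q^{1/2}$ of these cells, and their total mass is $O(L^2)$.

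Let $g^\sharp$ and $g^\flat$ be the functions in $\ell^2(\mathbb Z)$ whose Fourier transforms are the restrictions of $f_Y$ to the heavy and the light cells, respectively. Then $\mu_Y=g^\sharp+g^\flat$. By the previous paragraph and the definition of a light cell,
\[
E(g^\sharp,M_0)\ll L^2Y^{-k},\qquad E(g^\flat,Y^{k-1}Q)\ll Y^{-k}Q^{-1/3}.
\]
Let $\chi$ be the indicator function of $[0,(2Y)^k]\cap\mathbb Z$, and put $\mu^\sharp=\chi g^\sharp$ and $\mu^\flat=\chi g^\flat$. Their sum is $\chi\mu_Y=\mu_Y$. The Fourier transform of $\chi g$ is the convolution of $\widehat\chi$ and $\widehat g$ on $\mathbb R/\mathbb Z$. Minkowski's inequality therefore gives, for every $N\ge1$,
\[
E(\chi g,N)\le\Big(\int_0^1|\widehat\chi(\alpha)|\d\alpha\Big)^2E(g,N)\ll L^2E(g,N).
\]
This proves the lemma.
\end{proof}

\section{Points near curves}
We need two bounds for a binary inequality. The first is of van der Corput's type. The second uses the determinant argument that goes back to Jarn\'\i k \cite{Jar}; compare Branton and Sargos \cite{BS}. We include proofs because uniformity in $d$ is essential.

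\begin{lemma}\label{lem6.1}
Let $d\ne0$ and $M>0$, and consider the integers $x,x'\in(X,2X]$ with
\begin{equation}\label{6.1}
|x^k-x'^k+d|\le M .
\end{equation}
\begin{enumerate}
\item[(a)] If $|d|\ge X^{k-1}$ and $M\le X^{k-4/3}$, then there are $O(X^{2/3})$ solutions.
\item[(b)] If $M\le X^{k-3/2}$, then the number of solutions with $x$ in a given interval of length $O(X^{1/3})$ is $O\big(1+X(M/|d|)^{1/2}\big)$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may suppose that $|d|\le(2X)^k$, for otherwise there is no solution. Let $\mathscr J$ be the interval of real $x\in[X,2X]$ with $\frac12X^k\le x^k+d\le(3X)^k$. On $\mathscr J$ put $\phi(x)=(x^k+d)^{1/k}$. Then
\[
\phi''(x)=(k-1)d\,x^{k-2}\phi(x)^{1-2k},
\]
so that $|\phi''|\asymp\lambda$, where $\lambda=|d|X^{-k-1}\ll X^{-1}$. Put $\Delta=MX^{1-k}$. Every solution of \eqref{6.1} has $x\in\mathscr J$ and $|x'-\phi(x)|\le\Delta$. In particular, $x$ determines $x'$.

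(a) First suppose that $|d|\le X^{k-1/3}$. The difference $h=x'-x$ satisfies $|h|\asymp h_0$, where $h_0=|d|X^{1-k}$ lies in $[1,X^{2/3}]$. For fixed $h$, the function $(x+h)^k-x^k$ is monotone, with derivative of size $h_0X^{k-2}$. There are thus $O(1+X^{2/3}/h_0)$ choices for $x$. Summing over $h$ gives the claim.

Now suppose that $|d|>X^{k-1/3}$, so that $X^{-4/3}<\lambda\ll X^{-1}$. Put $R=\lfloor\frac12X^{1/3}\rfloor$. Every solution has $\|\phi(x)\|\le1/(2R)$. By means of the Fej\'er kernel, the number of solutions is
\[
\ll\frac XR+\frac1R\sum_{r=1}^R\Big|\sum_{x\in\mathscr J\cap\mathbb Z}e(r\phi(x))\Big| .
\]
By the second derivative test \cite[Theorem 2.2]{GK}, the inner sum is $O(X(r\lambda)^{1/2}+(r\lambda)^{-1/2})$. The total is therefore
\[
\ll XR^{-1}+X(R\lambda)^{1/2}+(R\lambda)^{-1/2}\ll X^{2/3}.
\]

(b) Let $\eta>0$ be a small constant depending on $k$. It suffices to count the solutions with $x$ in a subinterval of $\mathscr J$ of length $l\le\eta X^{1/3}$. Given three such solutions $(x_j,x_j')$, the determinant with rows $(1,x_j,x_j')$ is an integer. Replacing $x_j'$ by $\phi(x_j)$ changes it by $O(l\Delta)$, and the new determinant is $O(\lambda l^3)$. The integer is thus $O(X^{-1/6}+\eta^3)$, and so it vanishes.

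It follows that all these solutions lie on one line $x'=ax+b$. Since $|\phi''|\asymp\lambda$, the set on which $|\phi(x)-ax-b|\le\Delta$ consists of at most two intervals, each of length $O((\Delta/\lambda)^{1/2})$. It remains to note that $(\Delta/\lambda)^{1/2}=X(M/|d|)^{1/2}$.
\end{proof}

Now fix $i$ with $1\le i\le I$, and abbreviate
\begin{equation}\label{6.2}
Y=Y_i,\quad Z=Y_{i-1},\quad X_1=U_i,\quad X_2=V_{i-1},\quad X_3=U_{i-1},\quad\rho=Y^{2/k}.
\end{equation}
By \eqref{4.2}, and since $1/\theta\le1+2/k$, we have
\begin{gather}
X_1^k=Y^{k-1/3+\delta},\qquad X_2^k=Y^kZ^{2/3},\qquad X_3^k=Y^kZ^{4/3},\label{6.3}\\
Y/\rho\le X_1\le Y\le X_2\le X_3\le Z\le Y\rho .\label{6.4}
\end{gather}

\begin{lemma}\label{lem6.2}
Let $C\ll1$ and $n\in\mathbb Z$. Let $T$ be the number of choices of integers $x,x'\in(X_1,2X_1]$, $y,y'\in(X_2,2X_2]$ and $z,z'\in(X_3,2X_3]$ with
\begin{gather}
|n-y^k-z^k|\le CY^k,\qquad|n-y'^k-z'^k|\le CY^k,\label{6.5}\\
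|x^k+y^k+z^k-x'^k-y'^k-z'^k|\le Y^{k-5/3+\delta}.\label{6.6}
\end{gather}
Then $T\ll Y^{5/3+\delta}\rho^2$, uniformly in $n$.
\end{lemma}

\begin{proof}
By \eqref{6.5}, the numbers $z$ and $z'$ lie in an interval of length
\[
\ll X_2^kX_3^{1-k}=X_3Z^{-2/3}\le Z^{1/3}.
\]
For given $z$, the number $y$ lies in an interval of length
\[
\ll Y^kX_2^{1-k}=X_2Z^{-2/3}\le X_2^{1/3}.
\]
Put $D=y^k+z^k-y'^k-z'^k$. Then $D\ll X_1^k$, by \eqref{6.6}. Let $T_1$ count the solutions with $|D|\ge X_1^{k-1}$, and $T_2$ the others.

To estimate $T_1$, choose $z$, $z'$ and $y$ in $O(Z)$ ways. Since $D\ll X_1^k$, the number of choices for $y'$ is
\[
\ll1+X_1^kX_2^{1-k}\le1+Y^{-1/3+\delta}Z^{1/3}\ll Y^\delta\rho .
\]
The right hand side of \eqref{6.6} equals $X_1^kY^{-4/3}$, which is at most $X_1^{k-4/3}$. By Lemma \ref{lem6.1}(a), there are $O(Y^{2/3})$ choices for $x,x'$. Hence $T_1\ll Y^{5/3+\delta}\rho^2$.

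To estimate $T_2$, note that $x$ and $D$ determine $x'$. Thus $T_2\ll YT_3$, where $T_3$ counts the solutions of \eqref{6.5} with $|D|\le X_1^{k-1}$. If $z=z'$, then $y=y'$, because $X_1\le X_2$. Such solutions contribute $O(Z^{2/3})$ to $T_3$.

If $z\ne z'$, then we use Lemma \ref{lem6.1}(b) with $X=X_2$, $M=X_1^{k-1}$ and $d=z^k-z'^k$. From \eqref{6.3} and \eqref{6.4} we obtain
\[
M\le Y^{k-4/3+\delta}\rho\le Y^{k-5/6}\rho^{-1}\le X_2^{k-3/2}
\]
and
\[
|d|\ge|z-z'|X_3^{k-1}\ge|z-z'|Y^{k+1/3}.
\]
The number of pairs $y,y'$ is therefore $O(1+Y^{1/6+\delta/2}\rho^{3/2}|z-z'|^{-1/2})$. Summing over $z$ and $z'$, we find that
\[
T_3\ll Z^{2/3}+Z^{1/2}Y^{1/6+\delta/2}\rho^{3/2}\ll Y^{2/3+\delta/2}\rho^2 .
\]
Thus $T_2\ll Y^{5/3+\delta/2}\rho^2$, and the lemma follows.
\end{proof}

\section{Removing the light cells}
For $1\le i\le I$, let $\mu_{Y_i}=\mu_i^\sharp+\mu_i^\flat$ be the decomposition given by Lemma \ref{lem5.1}. In view of \eqref{4.2}, we have
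\begin{equation}\label{7.1}
E(\mu_i^\sharp,Y_{i+1}^k)\ll Y_i^{-k+\eps},\qquad E(\mu_i^\flat,V_i^k)\ll Y_i^{-k-\delta/3+\eps}.
\end{equation}
We first show that a convolution involving $\mu_i^\flat$ becomes uniformly small once the next two larger primes are included.

\begin{lemma}\label{lem7.1}
Let $1\le i\le I$. Suppose that $g$ lives at scale $V_i^k$, that $h$ lives at scale $Y_{i+1}^k$, and that
\[
V_i^k\|g\|_2^2\ll\Xi,\qquad Y_{i+1}^k\|h\|_2^2\ll\Xi .
\]
Then the function $F=g*h*\mu_i^\flat*\mu_{U_i}*\mu_{V_{i-1}}*\mu_{U_{i-1}}$ satisfies
\[
\|F\|_\infty\ll\Xi\,U_{i-1}^{-k}Y_i^{-\delta/7}.
\]
\end{lemma}

\begin{proof}
We use the notation \eqref{6.2}. The function $g*h*\mu_i^\flat*\mu_{X_1}$ is supported in $[0,CY^k]$ for some $C\ll1$. Fix $n\in\mathbb Z$, and let $\sigma$ be the restriction of $\mu_{X_2}*\mu_{X_3}$ to $[n-CY^k,n]$. Replacing $\mu_{X_2}*\mu_{X_3}$ by $\sigma$ does not change $F(n)$. By Cauchy's inequality,
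\begin{equation}\label{7.2}
|F(n)|\le\|g*\mu_i^\flat\|_2\,\|h*\mu_{X_1}*\sigma\|_2 .
\end{equation}
For the first factor, Lemma \ref{lem2.1} and \eqref{7.1} give
\[
\|g*\mu_i^\flat\|_2^2\ll\Xi\,Y^{-k-\delta/3+\eps}.
\]
For the second, Lemma \ref{lem2.1} gives
\[
\|h*\mu_{X_1}*\sigma\|_2^2\ll\Xi\,E(\mu_{X_1}*\sigma,Y^{k-5/3+\delta}).
\]
We bound this local mean square by \eqref{2.4}, and use \eqref{2.1} to pass from primes to integers. Lemma \ref{lem6.2} and \eqref{6.4} then show that it is
\[
\ll Y^{-k+5/3-\delta}L^6(X_1X_2X_3)^{-2}\,T\ll L^6\rho^4Y^{-k-8/3}.
\]
We insert these estimates into \eqref{7.2}. Since $X_3^k\le Y^{k+4/3}\rho^2$, we obtain
\[
F(n)\ll\Xi\,\rho^2Y^{-k-4/3-\delta/6+\eps}\ll\Xi\,X_3^{-k}Y^{8/k-\delta/6+\eps}.
\]
For large $k$ one has $8/k<\delta/42$, and the lemma follows.
\end{proof}

\begin{proof}[The proof of Lemma \ref{lem4.1}]
Let $g$ be the convolution of the measures $\mu_X$ as $X$ runs through the chain \eqref{4.5}. For $1\le i\le I$, let $g_i$ be the corresponding convolution for the part of this chain that runs from $V_i$ to $W_J$. Put
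\[
\tau=\mu_{Y_0}*\mu_{U_0}*\mu_{V_0},\qquad h_I=\mu_{W_1}*\dots*\mu_{W_J},
\]
and define $h_{i-1}=\mu_i^\sharp*h_i$ for $i=I,\dots,1$. The measure attached to our list is
\[
\nu=g*\tau*\mu_{Y_1}*\dots*\mu_{Y_I}*h_I .
\]
We take $\nu_1=g*\tau*h_0$ and $\nu_2=\nu-\nu_1$. Both functions live at scale $P^k$.

The function $g_i$ lives at scale $V_i^k$, and $h_i$ lives at scale $Y_{i+1}^k$. By Lemma \ref{lem2.2} and \eqref{4.3},
\begin{equation}\label{7.3}
P^k\|g\|_2^2\ll P^{1/k+\eps},\qquad V_i^k\|g_i\|_2^2\ll P^{1/k+\eps}.
\end{equation}
We also have
\begin{equation}\label{7.4}
Y_{i+1}^k\|h_i\|_2^2\ll P^{1/k+\eps}\qquad(0\le i\le I).
\end{equation}
For $i=I$ this is again Lemma \ref{lem2.2}, because $W_1=Y_{I+1}$. The other cases follow by descending induction, since Lemma \ref{lem2.1} and \eqref{7.1} give
\[
Y_i^k\|h_{i-1}\|_2^2\ll Y_i^\eps\,Y_{i+1}^k\|h_i\|_2^2 .
\]

Now convolve $h_0$ with $\mu_{V_0}$, $\mu_{U_0}$ and $\mu_{Y_0}$ in turn. As $Y_0,U_0,V_0,Y_1$ is a chain, Lemma \ref{lem2.1} and \eqref{2.5} apply at each stage. They show that $P^k\|\tau*h_0\|_2^2\ll P^{1/k+\eps}$. Together with \eqref{7.3}, this yields
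\[
\int_0^1|\widehat\nu_1(\alpha)|\d\alpha\le\|g\|_2\,\|\tau*h_0\|_2\ll P^{-k+1/k+\eps},
\]
which is the first bound in \eqref{3.1}.

It remains to estimate $\nu_2$. Replacing the measures $\mu_{Y_i}$ by $\mu_i^\sharp$ one at a time, we find that
\begin{equation}\label{7.5}
\nu_2=\sum_{i=1}^Ig*\tau*\mu_{Y_1}*\dots*\mu_{Y_{i-1}}*\mu_i^\flat*h_i .
\end{equation}
Among the factors of $g$ are $g_i$, $\mu_{U_i}$, $\mu_{V_{i-1}}$ and $\mu_{U_{i-1}}$. The $i$-th summand in \eqref{7.5} can thus be written as $F_i*\omega_i$, where
\[
F_i=g_i*h_i*\mu_i^\flat*\mu_{U_i}*\mu_{V_{i-1}}*\mu_{U_{i-1}}
\]
and $\omega_i$ is the convolution of the remaining probability measures. The function $F_i$ lives at scale $U_{i-1}^k$. By \eqref{7.3}, \eqref{7.4}, Lemma \ref{lem7.1} and \eqref{4.3},
\[
\|F_i\|_\infty\ll P^{1/k+\eps}U_{i-1}^{-k}Y_i^{-\delta/7}\ll P^{-1/k+\eps}U_{i-1}^{-k}.
\]

The factors of $\omega_i$ include $\mu_X$ for every $X$ in the part of the chain \eqref{4.4} that runs from $Y_0$ to $Y_{i-1}$. Convolution with further probability measures cannot increase the largest measure of an interval of given length. Since $U_{i-1}^k\ge Y_{i-1}^{k-1}$, Lemma \ref{lem2.2} shows that every interval of length $O(U_{i-1}^k)$ has $\omega_i$-measure $O(U_{i-1}^kP^{-k+\eps})$. Consequently,
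\[
\|F_i*\omega_i\|_\infty\ll P^{-k-1/k+\eps}.
\]
Summing over $i$ in \eqref{7.5} gives the second bound in \eqref{3.1}.
\end{proof}

\section{The theorem}
All that is left is to count the primes that have been used.

\begin{proof}[The proof of Theorem \ref{thm1.1}]
The regular list of Lemma \ref{lem4.1} has length $t=3I+2J+6$. We have $\log(1/\theta)\ge(\frac53-\delta)/k$, and $(1-\frac35\delta)^{-1}\le1+\frac23\delta$ for large $k$. Since $\delta=1/\log k$, it follows from \eqref{4.1} that
\begin{align*}
3I&\le\tfrac95k(\log k-\log\log k-\log14)+\tfrac65k,\\
2J&\le2k(\log k+\log\log k+\log14)+4 .
\end{align*}
Now $\frac65+\frac15\log14<\frac74$. For large $k$, therefore,
\[
t\le\tfrac{19}{5}k\log k+\tfrac15k\log\log k+2k-1 .
\]
Thus the hypothesis of the theorem implies that $s\ge t+4k$, and Lemma \ref{lem3.2} completes the proof.
\end{proof}

\end{document}
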